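# Regular stochastic chains: the continuity rates that rule out phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all continuity rates that force a regular probability kernel on a finite alphabet to have a unique stationary chain, that is, a unique $g$-measure. Let $r_n$ decrease to zero. Then every regular kernel with $\mathrm{var}_n=O(r_n)$ has a unique compatible chain if and only if $\liminf_n (r_1^2+\dots+r_n^2)/\log n=0$. No regularity of the sequence is assumed. The main step is the construction of a phase transition for every rate that violates this condition. The case $r_n=n^{-1/2}$ answers a question of Berger, Conache, Johansson and Öberg. We also find all increasing functions $\varphi$ for which summability of $\varphi(\mathrm{var}_n)$ implies uniqueness.

## 1. Introduction

A chain of infinite order, or $g$-measure [11], is a stationary process whose next symbol is drawn from a kernel that may depend on the entire past. A kernel on a finite alphabet is regular if it is continuous and bounded away from zero. Such a kernel admits at least one stationary chain, and it has a phase transition if it admits several. A problem going back to Doeblin and Fortet [5] is to decide how fast the variations $\mathrm{var}_n$ of the kernel must decay in order to rule out phase transition. We solve this problem for rates considered up to multiplicative constants.

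Doeblin and Fortet obtained uniqueness from $\sum\mathrm{var}_n<\infty$. Their condition was weakened by Harris [8] and Berbee [1], and Johansson and Öberg [9] replaced it by $\sum\mathrm{var}_n^2<\infty$. Johansson, Öberg and Pollicott [10] found a block criterion that also covers $\mathrm{var}_n=o(n^{-1/2})$. Berger, Conache, Johansson and Öberg [2] reached the rate $cn^{-1/2}$, $c<2$, for the variations of the logarithm of the kernel.

In the other direction, Bramson and Kalikow [4] gave the first regular kernel with a phase transition. Berger, Hoffman and Sidoravicius [3] gave one with variations in $\ell^p$ for each $p>2$. The existence of an example with $\mathrm{var}_n=O(n^{-1/2})$ is posed as an open problem in [2]. For attractive kernels, Gallo and Takahashi [7] characterized uniqueness by two properties of the chain, finitary coding and concentration of measure. They also pointed out the lack of general conditions that produce phase transition.

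Here we show that a rate $r_n$ allows phase transition exactly when $r_1^2+\dots+r_n^2$ eventually stays above a positive multiple of $\log n$. The uniqueness half is a short application of the block coupling of [10]. The substance of the result is the converse, which must handle every such sequence, including those that fall far below $n^{-1/2}$ on very long intervals. In [3, 4] the phase is passed from large scales to small ones by majority rules. A majority over $n$ sites cannot detect a bias much smaller than $n^{-1/2}$, so a different mechanism is needed.

Our kernels simulate a sequence of automata of growing size and reliability. Each automaton corrects the memory errors of the next one. The idea of a hierarchy of noisy machines comes from the work of Gács [6]. The correction procedure is in the spirit of coding with feedback and backtracking [14, 15], and we also use arithmetic codes [12]. No result of these works is needed in the proofs.

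Section 2 contains the definitions and two examples, and Section 3 the results. Section 4 introduces the components of the construction. The proofs are in Section 5.

## 2. Notation, standard definitions, and examples

**Notation.** Logarithms are in base 2, and $\mathbb Z_N=\mathbb Z/N\mathbb Z$ is identified with $\{0,\dots,N-1\}$. Time intervals consist of integers. A *local function of depth $d$* of a sequence $(x_t)$ is a process $f(t)=f(x_{t-1},\dots,x_{t-d})$.

**Chains of infinite order.** A *kernel* $P$ on a finite alphabet $A$ assigns a probability $P(\cdot\,|\,\underline x)$ on $A$ to every past $\underline x=x_{-1}x_{-2}\dots$. A stationary process is *compatible* with $P$ if $P$ is a version of its conditional law given the past. There is *phase transition* if several stationary laws are compatible with $P$.

**Continuity rates.** We put
$$\mathrm{var}_n=\sup\{|P(x_0|\underline x)-P(x_0|\underline y)|:\ x_0\in A,\ x_{-j}=y_{-j}\text{ for }1\le j\le n\}.$$
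The kernel is *regular* if $\inf P>0$ and $\mathrm{var}_n\to0$. A *rate* is a non-increasing sequence $r=(r_n)_{n\ge1}$ tending to zero. We write
$$S_n(r)=r_1^2+\dots+r_n^2 .$$

**Two lacunary examples.** Let $n_1=100$, and let $r_n=n_{j+1}^{-1/4}$ for $n_j<n\le n_{j+1}$. In both examples below, $S_{n_j}\sim\sqrt{n_j}$.

If $n_{j+1}=\lceil 2^{\sqrt{n_j}}\rceil$, then $\liminf S_n/\log n>0$, although $r_n\le2^{-\sqrt n/5}$ infinitely often.

If $n_{j+1}=2^{n_j}$, then $S_n/\log n\to0$ along $n=\sqrt{n_{j+1}}$, although $r_n=n^{-1/4}$ infinitely often.

## 3. Main results

**Theorem 1.** *For a rate $r$, the following are equivalent.*

1. *Every regular kernel on a finite alphabet with $\mathrm{var}_n=O(r_n)$ has a unique compatible stationary chain.*
2. $\displaystyle\liminf_{n\to\infty}\frac{S_n(r)}{\log n}=0$.

Thus the first lacunary example allows phase transition and the second does not. The choice $r_n=n^{-1/2}$ gives the example asked for in [2].

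**Corollary 1.** *Some regular kernel with $\mathrm{var}_n=O(n^{-1/2})$ has a phase transition.*

Because Theorem 1 covers irregular rates, it also determines how far the square summability criterion of [9] can be extended.

**Corollary 2.** *Let $\varphi$ be non-decreasing on $[0,1]$ and vanish only at $0$. The condition $\sum_n\varphi(\mathrm{var}_n)<\infty$ implies uniqueness for all regular kernels if and only if*
$$\sum_{j\ge1}\ \inf_{2^{-j}\le u\le1}\frac{\varphi(u)}{u^2}=\infty .$$

For instance, if $\varphi(u)=u^2|\log u|^{-\alpha}$ near zero, the implication holds exactly when $\alpha\le1$.

Theorem 1 follows from the next two theorems, the second being applied to a multiple of $r$.

**Theorem 2.** *A regular kernel with $\liminf S_n(\mathrm{var})/\log n=0$ has a unique compatible stationary chain.*

**Theorem 3.** *There are a finite alphabet $\mathbb A$ and a constant $\kappa_0$ with the following property. For every rate $r$ with $\liminf S_n(r)/\log n>\kappa_0$, some regular kernel on $\mathbb A$ has a phase transition and satisfies $\mathrm{var}_n\le r_n$ for all large $n$.*

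If a chain compatible with a regular kernel is a finitary coding of an i.i.d. process, then it is the only compatible chain ([7, Theorems 3 and 4], see also [13]). So no bound $\mathrm{var}_n=O(r_n)$ with $r$ violating condition 2 can guarantee a feasible coupling-from-the-past algorithm.

The alphabet $\mathbb A$ is large, and we do not claim that our kernels are attractive. We also do not determine the best value of $\kappa_0$.

## 4. Machines

A dependence of size $\delta$ at distance $n$ can store about $n\delta^2$ bits, unreliably, for a time $n$. When $r$ drops sharply, the remote past can still be detected by adding up symbols over a long time $n$. This requires a reliable counter with about $\log n$ bits. We shall show that the storage available at all smaller scales can be merged into one reliable memory, losing only a constant factor.

**Constants.** Let $q=2^{30}$. We choose, in this order, a small $\varepsilon>0$, a large power of two $\Gamma$, a large $\kappa$ and a large integer $M_0$. The letter $C$ denotes constants that depend on none of these. A parameter is *large* if it exceeds a bound depending only on $\varepsilon$ and $\Gamma$. For $i\ge1$ put
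$$\delta_i=q^{-i},\qquad b_i=\Gamma q^{2i}.$$

**The kernels.** A symbol $x_t=(\beta_t,\xi_t,\eta_t,\zeta^1_t,\dots,\zeta^8_t)$ belongs to
$$\mathbb A=\mathbb Z_{2^{M_0}}^3\times\{\pm1\}^2\times\{\pm1\pm\mathrm i\}^8 .$$
Given the past, $\beta_t,\xi_t,\eta_t$ and the real and imaginary parts of the $\zeta_t^\nu$ are independent. The sign $\eta_t$ is fair. The conditional means of $\xi_t$ and $\zeta_t^\nu$ are
$$\sum_{i\ge1}\delta_i\big(v_i(t)-v_i(t-b_i)\big)\qquad\text{and}\qquad\sum_{i\ge1}\delta_iz_i^\nu(t).\tag{1}$$
The *signals* $v_i$ and $z_i^\nu$ are local functions with $0\le v_i\le1$ and $|z_i^\nu|\le1$. With probability $1-e^{-M_0}$, the coordinate $\beta_t$ takes a *prescribed value*, which is a function of $x_{t-1}$. Otherwise it is uniform on the remaining values. These kernels are uniformly bounded away from zero. We write $\tilde\xi_t,\tilde\zeta_t$ for the variables minus their conditional means.

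For every interval $J$, telescoping gives
$$\Big|\sum_{t\in J}\delta_i\big(v_i(t)-v_i(t-b_i)\big)\Big|\le\delta_i\min(b_i,|J|).\tag{2}$$
The right sides add up to at most $4\sqrt{\Gamma|J|}$. So if $K$ is large and $|J|\le11T'$, Azuma's maximal inequality shows that, with probability at least $1-e^{-2K}$,
$$\Big|\sum_{t\in J_1}\xi_t\Big|\le K\sqrt{T'}\quad\text{for all subintervals }J_1\subset J.\tag{3}$$

**Machines.** A machine has a *size* $M$, a *period* $T$, a *span* $\Theta\ge T$ and a *height* $I$. The period is a power of two with $T\le2^M$. To each *program* $F:\mathbb Z_{2^M}^3\to\mathbb Z_{2^M}$, the machine assigns:

- the rule for the prescribed value of $\beta_t$;
- the signals $z_i^\nu$ with $i\le I$ and $v_i$ with $b_i<\Theta$, all of depth at most $\Theta$;
- local functions $c,a,s$ (clock, sum and state) with values in $\mathbb Z_{2^M}$ and depth at most $T$.

A time $t$ is a *tick* if $T$ divides $c(t)$. It is a *failure* unless
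$$c(t)=c(t-1)+1,\qquad a(t)=a(t-1)+\xi_{t-1},$$
$$s(t)=\begin{cases}F(s(t-1),c(t),\tilde a)\ \text{ for some }\tilde a\text{ within }\sqrt\Theta\text{ of }a(t),&\text{if }t\text{ is a tick},\\ s(t-1),&\text{otherwise.}\end{cases}$$
Distances in $\mathbb Z_{2^M}$ are cyclic here. We require that, for every choice of the remaining signals and every past fixed before time $t-10T$,
$$\mathbb P\big(\text{there is a failure in }[t,t+T)\big)\le e^{-M}.\tag{4}$$

The *base machine* has $(M,T,\Theta,I)=(M_0,1,1,0)$. If $\beta_{t-1}=(c_0,a_0,s_0)$, it sets $c(t)=c_0+1$, $a(t)=a_0+\xi_{t-1}$ and $s(t)=F(s_0,c(t),a(t))$. This triple is the prescribed value of $\beta_t$.

**Registers.** A register consists of an index $i$, a coordinate $\nu$ (omitted from the notation), a number of bits $k$, and a local function $u(t)\in\mathbb Z_{2^k}$ called its *command*. Its *length* is $n=4kb_i$.

Let $g(t)$ be the integer whose binary digits, from most to least significant, are $\mathbf 1\{\eta_{t-1}=-1\},\dots,\mathbf 1\{\eta_{t-k}=-1\}$. For $\mu\in\mathbb Z_{2^k}$ let $\chi_t(\mu)=\exp(2\pi\mathrm i\,g(t)\mu/2^k)$. Choose $U$ with $U(t)-U(t-1)=u(t)$, and put
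$$y_t(\mu)=\delta_i^{-1}\operatorname{Re}\Big[\Big(\zeta_t-\sum_{i'<i}\delta_{i'}z_{i'}(t)\Big)\overline{\chi_t(\mu+U(t))}\Big],\qquad G_t(\mu)=\frac1n\sum_{j=1}^n\sum_{j'=1}^jy_{t-j'}(\mu).$$
The *value* $Z(t)$ is the least element of $\mathbb Z_{2^k}$ such that $Z(t)-U(t)$ maximizes $G_t$. It does not depend on the choice of $U$. It has depth at most $2n$ if $u$ and the signals $z_{i'}$, $i'<i$, have depth at most $n$.

The signal $z_i$ of a register will always have modulus one. The register *runs freely* at time $t$ if $z_i(t)=\chi_t(Z(t))$. It *slips* at $t$ if $Z(t)\ne Z(t-1)+u(t)$.

**Cells.** A *cell* of this register is an interval $[jn,(j+1)n)$, and its *cost* is $k$. It is *bad* if one of the sequences
$$\operatorname{Re}\big[\tilde\zeta_t\overline{z_i(t)}\big],\qquad\operatorname{Re}\big[\tilde\zeta_t\overline{\chi_t(\mu+U(t))}\big]\ \ (\mu\in\mathbb Z_{2^k}),\qquad\operatorname{Re}\chi_t(\mu)\ \ (\mu\ne0)$$
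has a sum of modulus greater than $\delta_in/q$ over an initial segment of the cell.

A *port cell* of index $i$ is an interval $[jb_i,(j+1)b_i)$, and its cost is 1. It is bad if the sum of $\tilde\xi_t$ over some initial segment has modulus greater than $\delta_ib_i/q$.

**Lemma 1.** *Consider finitely many cells of total cost $W$, each beginning at least one cell length after the time at which the chain is started. They are all bad with probability at most $p^W$, where $p=8e^{-\Gamma/C}$.*

*Proof.* Normalize $U$ to vanish at the start of each cell. There are at most $8^W$ ways to choose one sequence and one sign for each cell. Fix such a choice.

The chosen partial sums are martingales. For the third kind of sequence this holds after a time shift of at most $k$. Indeed, if $\mu$ is an odd multiple of $2^v$, then $\chi_t(\mu)$ is $\eta_{t-1-v}$ times a function of earlier symbols.

Stop each martingale when it exceeds its threshold, multiply it by its $\delta_i$, and add the results. If all thresholds are exceeded, the total exceeds $\Gamma W/q$. At any time at most 17 cells of each index contribute, and the $\delta_i$ decrease geometrically. So the squared increment is at most $C\sum\delta_i^2$, the sum being over the contributing cells. These bounds add up to at most $C\Gamma W$, and Azuma's inequality gives the result. ∎

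**Lemma 2.** *Suppose that a register runs freely on $[t_0,t_1]$ and that none of its bad cells meets $[t_0-n,t_1]$. Then it does not slip in $(t_0+14n,t_1]$. If moreover $z_i(t)=\chi_t(\mu+U(t))$ on $[t_0-n,t_0)$ for a fixed $\mu$, then $Z=\mu+U$ on $[t_0,t_1]$.*

*Proof.* Let $d_t(\mu)=\frac12|z_i(t)-\chi_t(\mu+U(t))|^2$. Define $D_t(\mu)$ from $d$ by the formula that defines $G_t(\mu)$ from $y$.

The signals of index greater than $i$ contribute at most $1/(q-1)$ to $y_t$. Hence, over intervals of length at most $n$, the sums of $y_t(\mu)$ and of $1-d_t(\mu)$ differ by at most $n/100$. The same is true with $\mu$ replaced by $\mu_t=Z(t)-U(t)$, at times when the register runs freely. In particular
$$\big|G_t(\mu)-\tfrac{n+1}2+D_t(\mu)\big|\le n/100 .$$

We also have $d_t(\mu)+d_t(\mu')\ge\frac12(1-\operatorname{Re}\chi_t(\mu-\mu'))$. Therefore $D_t(\mu)+D_t(\mu')\ge0.245\,n$ for $\mu\ne\mu'$. It follows that if $D_t(\mu)\le n/10$, then $\mu$ is the only maximizer of $G_t$. In that case $d_t(\mu)=0$, so $D_{t+1}(\mu)\le D_t(\mu)$, and $\mu$ remains the maximizer until $t_1$. This proves the second assertion.

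For the first, suppose that $D_t(\mu_t)>n/10$ during $14n$ consecutive steps. At each of them, $\sum_{j=1}^n d_{t-j}(\mu_t)>n/10$, and so
$$\max G_{t+1}-\max G_t\ \ge\ y_t(\mu_t)-\frac1n\sum_{j=1}^ny_{t-j}(\mu_t)\ \ge\ y_t(\mu_t)-0.91 .$$
Thus $\max G$ increases by at least $14\cdot0.08\,n$. This contradicts $|G_t|\le0.52\,n$. ∎

**Ports.** A port lets a local function of large depth send symbols to a machine. Suppose that $\Theta\le b_i\le2^{M-1}$. A *slot* of port $i$ is an interval $[t_0,t_0+b_i)$ with $c(t_0)\equiv0\pmod{2b_i}$. Its *reading time* is $t_0+b_i$.

A *sender* is a local function $\omega$ with values in $\{0,\dots,2^{20}-1\}$. Writing $j=c(t)\bmod 2b_i$, we set $v_i(t)=2^{-20}\omega(t-j)$ if $j<b_i$, and $v_i(t)=0$ otherwise.

**Lemma 3.** *With $C$ bits of memory, a program can produce a symbol at each reading time such that the following holds. If there is no failure in $(t_0-b_i,t_0+b_i]$ and the slot meets no bad port cell of index $i$, then this symbol is $\omega(t_0)$.*

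*Proof.* Let $\lambda=2^{-24}\delta_ib_i$. For large $\Gamma$ we have $\sqrt\Theta\le\lambda$. The signal $v_i$ contributes $16\lambda\omega(t_0)$ to $a(t_0+b_i)-a(t_0)$. By (2), the other signals contribute at most $2\delta_ib_i/(q-1)\le\lambda$. The noise contributes at most $\lambda$.

Both $t_0$ and $t_0+b_i$ are ticks. At $t_0$ the program stores $\lfloor\tilde a/\lambda\rfloor\bmod2^{25}$. At the reading time it then knows $16\lambda\omega(t_0)$ modulo $2^{25}\lambda$, with an error of at most $5\lambda$. This determines $\omega(t_0)$. ∎

A slot is *misread* if the symbol produced is not the one sent. In the absence of failures, a port cell meets at most one slot of its port.

**Extensions.** A machine of size $M'$, period $T'$ and state $s'$ *extends* a given machine if two conditions hold. First, it is obtained by fixing one program for the given machine and specifying further signals. Second, for every program and every choice of the remaining signals, all compatible stationary chains satisfy
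$$\mathbb P\big(s(0)\not\equiv s'(0)\bmod2\big)\le C/\sqrt{\min(M,M')}.\tag{5}$$

**Lemma 4.** *Let $M,M'$ be large. Suppose that one bit of the sender of port $i$ equals the parity of $s'(t)$ whenever the old machine has no failure in $(t-H,t]$. If $H,b_i\le2^{M/4}$ and $M'b_i\le T'$, then the old program can ensure (5) using $C\log M$ bits.*

*Proof.* Let $\ell$ be a power of two between $\sqrt{\min(M,M')}$ and twice that number. The old program divides the slots into groups of $\ell$ according to its clock. After each group it sets the parity of its state to the majority of the bits read.

Then $s(0)\equiv s'(0)\pmod 2$ unless one of the following occurs.

- The old machine fails in the last $H+6\ell b_i$ steps, or the new one in the last $T'$ steps. By (4), this has probability at most $Ce^{-\min(M,M')/2}$.
- At least $\ell/2$ bad port cells meet the last $6\ell b_i$ steps. By Lemma 1, this has probability at most $2^{6\ell+1}p^{\ell/2}\le e^{-\ell}$.
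- The new machine ticks in the last $6\ell b_i$ steps. By stationarity and (4), this has probability at most $6\ell b_i/T'+2e^{-M'}$.

These bounds imply (5). ∎

## 5. Proof of the results

Sections 5.2 and 5.3 give two ways of extending a machine, and Section 5.5 combines them. Signals that a machine must specify, and that we do not mention, are zero.

### 5.1. Proof of Theorem 2

We use a block coupling as in [10]. Let $\pi=\inf P$ and $S_n=S_n(\mathrm{var})$. Fix a small $\theta>0$, and take $k_0\ge1$ such that $\mathrm{var}_{k_0}^2\le\theta^2/2$.

Divide $[0,n)$ into the block $[0,k_0)$ and at most $2S_n/\theta^2+1$ further blocks, each with $\sum\mathrm{var}_k^2\le\theta^2$. A *trial* generates two chains block by block, using a maximal coupling for each block. It ends when a block differs or when $n$ symbols have agreed, and then a new trial begins.

The first block agrees with probability at least $\pi^{k_0}$. Given agreement so far, the two laws of a later block have relative entropy at most $|A|\theta^2/\pi$. By Pinsker's inequality, this block differs with probability at most $C_P\theta\le1/2$, where $C_P$ depends only on $P$. So each trial is completed with conditional probability at least
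$$p_n=\pi^{k_0}2^{-2S_n/\theta^2-1}.$$

The expected number of trials begun before time $N$ is therefore at most $(N+n)/(np_n)$. The expected number of disagreements before time $N$ is at most
$$(N+n)\big(k_0/(np_n)+C_P\theta\big).$$
By hypothesis, $np_n\to\infty$ along a subsequence. Hence any two compatible stationary chains can be coupled with an arbitrarily small expected density of disagreements. By stationarity they give the same probability to each cylinder. ∎

### 5.2. Extension using one index

**Proposition 1.** *Consider a machine with parameters $(M,T,\Theta,I)$, an index $i>I$ and a power of two $k$. Suppose that $M$ and $k$ are large and that $\Theta\le b_i\le2^{\min(M,k)/4}$. Put $n=4kb_i$. Then the machine has an extension of size $k$, period $T'=32n$, span $k^2T'$ and height $i$. The new signals have index $i$ and depth at most $40n$.*

*Proof.* We use four registers of index $i$, with $k$ bits each. Two of them run freely, with commands $1$ and $\xi_{t-1}$. Their values are $c'$ and $a'$.

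The other two are numbered 0 and 1 and have command zero. The one numbered $\lfloor c'(t)/T'\rfloor\bmod2$ is *active*. It runs freely, and its value is $s'(t)$. With $j=c'(t)\bmod T'$, the inactive one has the signal
$$\chi_t\big(F(s'(t),\,c'(t)-j+T',\,a'(t-j))\big).$$

Start the chain at time $-10T'$. With probability at least $1-e^{-k}$, the interval $[-9T',2T')$ meets no bad register cell and satisfies (3) with $K=k$. On this event, Lemma 2 shows that $c'$ and $a'$ have the correct increments after time $-8T'$.

In each subsequent period between ticks, the active value is constant after $15n$ steps. So the signal of the inactive register encodes a single value during the last $n$ steps of the period. By Lemma 2, this register holds that value throughout the next period. By (3), the third argument of $F$ is within $k\sqrt{T'}$ of the value of $a'$ at the tick. Thus there is no failure in $[0,T')$, which proves (4).

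Finally we send the parity of $s'$ through port $i$ and apply Lemma 4. ∎

### 5.3. Extension using many indices

**Proposition 2.** *Consider a machine with parameters $(M,T,\Theta,I)$, indices $I<i_1<\dots<i_L$ and powers of two $k_l\ge q^2$. Put*
$$n_l=4k_lb_{i_l},\qquad K_l=k_1+\dots+k_l,\qquad K=K_L,\qquad T'=256\hat K^3n_L,$$
*where $\hat K$ is the power of two in $[K,2K)$. Suppose that $K$ and $M$ are large, that*
$$n_{l+1}\ge8n_l,\qquad n_1\ge q^2\Theta,\qquad\log T'\le\varepsilon^2\min(K,M),\tag{6}$$
*and that one of the following holds:*

*(a) $K\le1000M$ and $\Theta\le b_{i_1}$;*

*(b) $T'\le2^{k_l}n_l$ for all $l$, and either $2KT\le n_1$ or $n_l\le2^{k_l}$ for all $l$.*

*Then the machine has an extension of size $m=\lfloor K/4\rfloor$, period $T'$, span $100K^2T'$ and height $i_L$. The new signals of index $i_l$ have depth at most $40n_l$. There is one more new signal $v_{i_*}$, with $i_*>i_L$, $b_{i_*}\le n_L$ and depth at most $40n_L$. It is the only signal that depends on the new program.*

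*Proof.* Until Step 5, failures and the clock $c$ are those of the old machine. Let $i_*$ be the largest index with $b_{i_*}\le n_L$. Then $i_*>i_L$ and $b_{i_*}\ge\Theta$. Put $K_0=0$ and $R=44\lceil K/M\rceil$, so that $R\le\varepsilon K$. Since $L\le\log T'$, condition (6) gives
$$L\log(CK/L)+\log n_L\le\varepsilon K.\tag{7}$$

The *weight* $w(x)$ of an integer, or of an element of $\mathbb Z_{2^{2m}}$, is the least number of terms $\pm2^j$ whose sum is $x$. In a shortest such sum the exponents are distinct.

**Step 1: tapes.** A time $t$ is *calm* if there is no failure in $(t-T,t]$. It is *quiet* if all times in $[t-10n_L,t]$ are calm. A *stretch* is a maximal interval of calm times. A calm time $t$ is a *sampling time of level $l$* if $n_l$ divides $c(t)$ or if $t$ begins a stretch.

On each of the eight coordinates $\zeta^\nu$ we place freely running registers of indices $i_l$, with $k_l$ bits. They hold the digits of a number
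$$X(t)=\sum_l2^{K_{l-1}}\bar Z_l(t),$$
which we call a *tape*. The tape receives an integer command $u(t)$ of depth at most $2T$. The registers are defined by induction on $l$. With $X_{<l}=\sum_{j<l}2^{K_{j-1}}\bar Z_j$, register $l$ has the command
$$u_l(t)=\big\lfloor(X_{<l}(t-1)+u(t))/2^{K_{l-1}}\big\rfloor\bmod2^{k_l}.$$
Its digit is
$$\bar Z_l(t)=Z_l(\tau)+\sum_{\tau<t'\le t}u_l(t')\ \bmod 2^{k_l}.$$
Here $\tau$ is the last sampling time of level $l$ in $[t-2n_l,t]$, and $\tau=t$ if there is none. By induction, $\bar Z_l$ has depth at most $4n_l$.

The digits of $X(t-1)+u(t)$ are $\bar Z_l(t-1)+u_l(t)\bmod2^{k_l}$. Hence
$$X(t)\equiv X(t-1)+u(t)+\sum_l\sigma_l(t)\pmod{2^K},$$
where the *error* $\sigma_l(t)$ is $2^{K_{l-1}}$ times the difference between $\bar Z_l(t)$ and that digit. In particular $|\sigma_l(t)|<2^{K_l}$.

If $\sigma_l(t)\neq0$, then register $l$ slipped in $[t-2n_l,t]$. By Lemma 2, one of its bad cells then meets $[t-20n_l,t]$.

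The command $u$ will be the sum of an *update*, defined in Step 4, and a *correction*, given by Lemma 5.

**Step 2: the good event.** Start the chain from any past at time $-10T'$. Put $J=[-9T',2T')$ and $J'=[-8T',T')$.

A *skeleton* consists of a time $\tau\in J'$ and times $t_l\in n_l\mathbb Z$, $1\le l\le L$, such that each $t_l$ is within $10n_{l+1}$ of $t_{l+1}$ or of $\tau$. Here $t_{L+1}=\tau$ and $n_{L+1}=n_L$. The cells of the skeleton are, for each $l$, the port cells and register cells of index $i_l$ within $40n_l$ of $t_l$. There are at most $9T'\,42^Ln_L\le e^K$ skeletons, and each has at most $CK$ cells.

Let $\mathcal G$ be the event that the following hold.

- **(G1)** At most $R$ of the intervals $[jT,(j+1)T)\subset J$ contain a failure.
- **(G2)** The bound (3) holds.
- **(G3)** Any $2\hat K$ consecutive port cells of index $i_*$ in $J$ include fewer than $\hat K/2$ bad ones.
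- **(G4)** In case (a), the bad cells of each skeleton have total cost at most $\varepsilon K$. In case (b), the bad register cells in $J$ have total cost at most $\varepsilon K$.

We check that each condition fails with probability at most $e^{-2K}$. If (G1) fails, then $R/11$ of these intervals have the same $j\bmod11$. By (4), this has probability at most $(11T'e^{-M})^{R/11}\le e^{-2K}$.

By Lemma 1, (G3) fails with probability at most $11T'\,4^{\hat K}p^{\hat K/2}$. In case (a), (G4) fails with probability at most $e^K2^{CK}p^{\varepsilon K}$. In case (b), each level $l$ has at most $C2^{k_l}$ cells in $J$, so the bound is
$$p^{\varepsilon K/2}\prod_{\text{cells}}(1+p^{\mathrm{cost}/2})\le p^{\varepsilon K/2}e^L .$$
All three bounds are at most $e^{-2K}$ for large $\Gamma$. Thus $\mathbb P(\mathcal G)\ge1-e^{-m}$.

From now on we work on $\mathcal G$, in and near $J'$. The non-calm times are covered by $R$ intervals of length $2T$. The non-quiet times are covered by $R$ intervals of length $11n_L$. If $2RT\le n_1$, then sampling times of level $l$ are at most $2n_l$ apart, and errors occur only at sampling times. This holds in case (a), and under the first alternative of (b).

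**Step 3: a stable view of the tapes.** The following lemma is proved in Section 5.4.

**Lemma 5.** *One can choose the corrections, and for each tape a local function $V(t)\in\mathbb Z_{2^{2m}}$ of depth at most $11n_L$, with the following property. For consecutive quiet times $t<t'$, call*
$$V(t')-V(t)-(\text{the sum of the updates in }(t,t'])$$
*a jump. Whatever the updates are, on $\mathcal G$ the jumps in $J'$ have total weight at most $C\varepsilon K$. The corrections use at most $M/2$ bits of the old machine. In case (a) they also use the ports $i_l$, with senders of depth at most $10n_l$.*

**Step 4: coding and writing.** Choose an absolute constant $\gamma>0$ such that at most $2^{m/3}$ elements of $\mathbb Z_{2^{2m}}$ have weight at most $\gamma m$. Let $\alpha$ be uniform in this group. If $d\not\equiv0\pmod{2^m}$, then $\alpha d$ is uniform on a subgroup with more than $2^m$ elements. By a union bound, we can fix $\alpha$ such that $w(d)+w(\alpha d)>\gamma m$ for all such $d$.

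Define the *classes*
$$\mathcal C_y=\{(d,\alpha d):d\in\mathbb Z_{2^{2m}},\ d\equiv y\bmod2^m\},\qquad y\in\mathbb Z_{2^m}.$$
In the distance given by the sum of the two weights, distinct classes are more than $\gamma m$ apart. For a pair $W$, let $\operatorname{val}W$ be the label of a nearest class.

Group the eight views into four pairs $W^c,W^a,W^0,W^1$, called *words*. At every time $t$, the updates of the tapes of $W^c$ include $(1,\alpha)$, and those of $W^a$ include $\xi_{t-1}(1,\alpha)$.

Let $t^*$ be the last quiet time in $[t-T'/8,t]$. It exists on $\mathcal G$; when there is none, the following functions are set to zero. Put
$$c'(t)=\operatorname{val}W^c(t^*)+t-t^*,\qquad a'(t)=\operatorname{val}W^a(t^*)+\sum_{t^*\le t'<t}\xi_{t'},\qquad s'(t)=\operatorname{val}W^{j}(t^*),$$
where $j=\lfloor c'(t)/T'\rfloor\bmod2$. The word $W^j$ is called *active*, and $W^{1-j}$ *inactive*. These three functions have depth at most $T'$. At a quiet time they can be computed from the last $11n_L$ symbols.

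At quiet times each word has a *target*. For $W^c$, $W^a$ and the active word, it is the union of all classes. For the inactive word, it is the union of the classes with labels
$$F\big(s'(t),\,T'\lfloor c'(t)/T'\rfloor+T',\,\tilde a\big),$$
where $\tilde a$ is chosen as follows. Let $\Lambda$ be the power of two in $[4K\sqrt{T'},8K\sqrt{T'})$. If $c'(t)\bmod T'<T'/2$, then $\tilde a$ is the multiple of $\Lambda$ nearest to $a'(t)$. Otherwise $\tilde a$ takes both values $\Lambda\lfloor a'(t)/\Lambda\rfloor$ and $\Lambda\lfloor a'(t)/\Lambda\rfloor+\Lambda$.

The remaining updates are *moves*. A move adds $\pm2^x$, with $x<2m$, to one tape, so there are at most $8\hat K$ possible moves. According to the old clock, group the slots of port $i_*$ into *ballots* of $\hat K$ slots, and the ballots into *sweeps* of $8\hat K$ ballots. Assign each move to its own ballot of the sweep.

In each slot, the sender votes yes if the time is quiet and the move would bring its word closer to its target. Otherwise it votes no. The old program counts the votes. The move is executed at the last reading time of the ballot if that time is calm and more than half of the votes read were yes.

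At quiet times the sender also sends the parity of $s'$, for use in Lemma 4 with $H=11n_L$. These tasks need only $C\log(KM)$ bits of the old machine.

**Step 5: verification.** Consider a ballot that is calm from $b_{i_*}$ steps before its start until its last reading time. By Lemma 3 and (G3), its move is executed if all votes are yes, and only if some vote is yes. Call such an executed move *genuine* if no nonzero jump occurs between the last yes vote and the execution. A genuine move brings its word closer to the target in force at that vote.

Each stretch contains the end of at most one ballot that is not calm in the above sense. Each nonzero jump affects at most one ballot. So the jumps and the non-genuine moves in $J'$, which we call *disturbances*, have total weight
$$\varrho\le C\varepsilon K<\gamma m/3 .$$

*Claim.* Suppose that the target of a word is constant on the quiet times of a subinterval of $J'$ of length $T'/8$. Then there is a class $\mathcal C_y$ in this target with the following property. From some quiet time of that interval on, the word is within $\varrho$ of $\mathcal C_y$ at all quiet times, for as long as $\mathcal C_y$ remains in its target. For $W^c$ and $W^a$, we first subtract the accumulated multiples of $(1,\alpha)$, which preserve the target.

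To prove the claim, note that the length of a sweep lies between $11n_L$ and $16\hat K^2n_L$. So the interval contains at least $2K-3R-2-\varrho$ entirely quiet sweeps without disturbance. If such a sweep begins at positive distance from the target, some move lowers that distance. That move is executed unless an earlier genuine move has already lowered it.

The distance is initially at most $4m\le K$. It can be raised only by disturbances, and by one move voted for before the interval. Hence it is zero at the start of one of these sweeps, and the word then lies in some $\mathcal C_y$. While the word is within $\varrho$ of $\mathcal C_y$, all other classes are more than $\gamma m-\varrho$ away, so genuine moves bring it closer to $\mathcal C_y$. This proves the claim.

By the claim, $c'$ and $a'$ have the correct increments after time $-7T'$. Consider a subsequent period between ticks of $c'$. By the claim, the value of the active word is constant after the first eighth of the period. For the inactive word there are two cases.

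- If $\lfloor a'/\Lambda\rfloor$ is constant in the second half of the period, the claim applies in the fifth eighth.
- Otherwise $a'$ visits a multiple $\tilde a$ of $\Lambda$. By (G2), it stays within $\Lambda/4$ of $\tilde a$ throughout the period. The claim then applies in the second eighth, and the resulting class stays in the target until the period ends.

In both cases the inactive word has the value required by $F$ at all quiet times in the last quarter of the period. The corresponding $\tilde a$ is within $10K\sqrt{T'}$ of the value of $a'$ at the tick. The word keeps this value during the next period, when its target is the union of all classes.

So on $\mathcal G$ the new machine has no failure in $[0,T')$. This proves (4), and Lemma 4 gives (5). ∎

### 5.4. Proof of Lemma 5

**Case (b).** We use no corrections and put $V=X\bmod2^{2m}$. A jump is then a sum of errors.

Within a run of quiet times, errors of level $l$ occur only when $n_l$ divides $c$. The gaps between such runs are longer than a cell. So the errors of level $l$ in one cell contribute to at most four jumps.

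There are at most $2^{k_l}$ such errors. Indeed, their number is at most $2R+2\le T'/n_l$ under the first alternative of (b), and at most $n_l$ under the second. Each of the four contributions is thus a multiple of $2^{K_{l-1}}$ of modulus less than $2^{K_l+k_l}$, and so it has weight at most $2k_l$. Errors occur only within $20n_l$ of bad cells, so (G4) gives the result.

**Case (a).** Here the $k_l$ may be bounded, and errors are frequent. An error will be repaired by the levels above it, each of which sees it for a limited time and continues the work of the level below. Note that $R\le C$.

We describe the procedure for one tape. The eight tapes share the ports, since one port symbol can carry eight instructions with five possibilities each.

**Rounds.** Cut each stretch at the times when $n_l$ divides $c$, and continue this partition periodically beyond the stretch. The pieces are the *rounds of level $l$*. Each contains $2k_l$ slots of port $i_l$. The *parent* of a round of level $l<L$ is the round of level $l+1$ that follows the one containing it.

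A round starting at $t_0$ is *sound* if $[t_0-3n_l,t_0]$ lies in the stretch. It is *complete* if $[t_0-3n_l,t_0+n_l]$ does. The descendants of a sound round are complete and lie in $[t_0-2n_l,t_0)$.

The *terms* of a round of level $l$ are the errors and corrections of level $l$ that occur in it and in its stretch. Its *balance* $Q$ is the integer sum of its terms so far and the terms of all its descendants. In a sound round, an error can occur only at the first instant.

**The old program.** The program keeps integers $h_l\in[0,K_l]$ and $h_l^*\in[0,K_{l-1}]$. The number $h_l$ is the position of a head on the tape, and $h_l^*$ will be its position at the start of the next round. At each tick the program applies three rules in order.

1. At a reading time of port $i_l$, it obeys the instruction read. *Down* lowers $h_l$ by one, and *up* raises it by one. *Add* $\pm$ orders the correction $\pm2^{h_l}$ and then raises $h_l$ by one. *Wait* does nothing. An instruction is ignored if it would take $h_l$ out of range, or if rule 3 lowered $h_l$ after the slot began.
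2. When a round of level $l$ starts, it sets $h_l:=h_l^*$ and then $h_l^*:=K_{l-1}$.
3. For $l=2,\dots,L$ in turn, it sets
$$h_l^*:=\min(h_l^*,\,h_{l-1}+j_{l-1}),\qquad h_l:=\min(h_l,\,h_l^*+4k_l).$$
Here $j_{l-1}$ is the number of readings left in the current round of level $l-1$.

A correction ordered at time $t$ can be read from $s(t-1)$ and $s(t)$. It is included in $u(t)$ if $t$ is calm.

Rule 3 makes these data small enough to store. It ensures that $h_l^*\le h_{l-1}+2k_{l-1}$ and $h_l\le h_l^*+4k_l$. After we subtract the accumulated allowances, the sequence $h_1,h_2^*,h_2,\dots,h_L$ becomes non-increasing, with values in $[-6K,K]$. There are at most $(CK/L)^{2L}$ such sequences. By (7), the heads and the ports need at most $C\varepsilon K\le M/2$ bits. A state that encodes no such sequence is interpreted as the zero sequence.

Within a round, $h_{l-1}+j_{l-1}$ is never below the final value of $h_{l-1}$. So at the end of a round of level $l\ge2$ contained in a stretch, $h_l^*$ equals the least final head position among the rounds of level $l-1$ inside it. Earlier in the round it is at least that number.

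**The sender.** The sender of port $i_l$ sends *wait* unless the current round is sound and calm so far. If it is, let $o$ be the largest integer in $[0,K_l]$ such that $2^o$ divides $Q$. The sender sends *down* if $o<h_l$, *up* if $o>h_l$, and *wait* if $o=h_l=K_l$. If $o=h_l<K_l$, it sends *add*, with a sign that lowers $w(Q)$. Such a sign exists because the lowest term of a shortest expression for $Q$ is $\pm2^o$. This sender has depth at most $10n_l$.

**Complete rounds.** We measure progress by
$$Y=\min(h_l,\,2o-h_l),$$
which satisfies $Y\le\min(o,h_l)$. An instruction that is correctly read and obeyed raises $Y$ by one, unless $Y=K_l$, in which case it leaves $Y$ unchanged. Any instruction lowers $Y$ by at most one.

For a complete round $B$ of level $l$, let $\phi(B)$ be the number of its misread slots. Let $d(B)$ be $K_l$ minus its final value of $Y$. Among the rounds of level $l-1$ inside $B$ or inside the round preceding $B$, let $B'$ have the largest $d$. For $l=1$ we put $d(B')=0$. We claim that
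$$d(B)\le\max\{\phi(B),\ d(B')-k_l+2\phi(B)\}.\tag{8}$$

Let $y=K_{l-1}-d(B')$. When $B$ starts, rule 2 gives $h_l$ the least final head position of the children of $B$. The number $o$ is at least the least of their final values of $o$, because $2^{K_{l-1}}$ divides the errors of level $l$. Hence $Y\ge y$ at the start. For $l=1$ this holds because $h_1=0$. Moreover $h_l^*\ge y$ throughout $B$.

Suppose that rule 3 lowers $h_l$. If $o<h_l$ afterwards, then $Y$ has increased by at least one. Otherwise $Y=h_l\ge y+4k_l$ afterwards. If the second case ever occurs, the final value of $Y$ is at least $y+2k_l$. If it never occurs, then each correctly read slot either raises $Y$ or leaves it at $K_l$, and each misread slot lowers it by at most one. The final value is then at least $\min(K_l-\phi(B),\,y+2k_l-2\phi(B))$. This proves (8).

Iterating (8) gives a level $l_0\le l$ and a *chain* of rounds $B_{l_0},\dots,B_l=B$, with $B_{j-1}$ starting within $n_j$ of the start of $B_j$, such that the interval
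$$\mathcal I(B)=[K_{l_0}-d(B),\,K_l]\quad\text{has length at most}\quad2\sum_{j=l_0}^l\phi(B_j).\tag{9}$$
This interval contains $K_{l_0},\dots,K_l$. The final balance of $B$ is an integer multiple of $2^{\min\mathcal I(B)}$.

**The view.** At a quiet time $t$, call a term of the current stretch *open* if it has already occurred and its ancestor round of level $L$ has not ended. Open terms are less than $3n_L$ steps old. Put
$$V(t)=X(t)-(\text{the sum of the open terms})\bmod2^{2m}.$$

If $t$ and $t+1$ are both quiet, the jump is zero or is the final balance of a complete round of level $L$. The chain of that round is covered by a skeleton. By (9), Lemma 3 and (G4), its balance is divisible by $2^{2m}$. So all these jumps vanish.

Now let $t'>t+1$ be consecutive quiet times. The jump is the sum of the terms that are open at $t$ or occur in $(t,t']$, and that are not open at $t'$. The terms of a complete round and its descendants are either all in this sum or all outside it. Complete rounds of level $L$ again contribute zero. Two kinds of contribution remain:

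- final balances of complete rounds of level $l<L$ with an incomplete parent; such a round lies within $5n_{l+1}$ of an endpoint $\tau\in[t,t']$ of its stretch;
- terms of incomplete rounds of level $l$; these lie within $4n_l$ of such an endpoint.

There are at most $2R\le C$ endpoints in all. So it suffices to bound by $C\varepsilon K$ the weight of the contributions attached to one endpoint $\tau$.

**The first kind.** For $l<L$, consider the complete rounds $B$ of level $l$ in the stretch of $\tau$ and within $5n_{l+1}$ of $\tau$. Let $\mathcal I_l$ be the longest of their intervals $\mathcal I(B)$, or $\{K_l\}$ if there is no such round.

By Vitali's covering lemma, some disjoint subfamily of the $\mathcal I_l$ has total length at least one third of the measure of their union. The chains of disjoint intervals occupy disjoint sets of levels, so one skeleton covers all of them. By (9) and (G4), $|\bigcup\mathcal I_l|\le6\varepsilon K$.

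We must also account for carries. The terms of levels at most $l$ in this stretch and within $8n_{l+1}$ of $\tau$ have moduli adding up to at most
$$U_l=Cn_{l+1}\sum_{j\le l}k_j2^{K_j}/n_j .$$
Let $\mathcal I_l^+$ be $\mathcal I_l$ extended to the right up to $\log U_l$, and let $\Omega=\bigcup\mathcal I_l^+$. We have $U_l\ge8U_{l-1}$ and
$$\log U_l\le\max(\log U_{l-1},K_l)+\log(Ck_ln_{l+1}/n_l).$$
So the extensions add at most $\sum_l\log(Ck_ln_{l+1}/n_l)$ to the measure of the union. By (7), $|\Omega|\le C\varepsilon K$.

Let $[x_1,x_2]$ be a component of $\Omega$. The contributions from the levels with $\mathcal I_l^+\subset[x_1,x_2]$ add up to a multiple of $2^{x_1}$ of modulus at most $2^{x_2+1}$. This sum has weight at most $x_2-x_1+2$. The first kind therefore has total weight at most $|\Omega|+2L\le C\varepsilon K$.

**The second kind.** We apply (G4) to a skeleton with every $t_l$ within $n_l$ of $\tau$. At each level at most six errors are involved. A nonzero one has weight at most $k_l$ and requires a bad register cell of the skeleton. So the errors have total weight at most $6\varepsilon K$.

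In an unsound round the sender sends *wait*. Apart from the first reading of each port in the stretch, a correction there requires a bad port cell. This gives at most $\varepsilon K+L$ corrections.

There remains at most one sound but incomplete round at each level. If it begins with a nonzero error, we charge its at most $2k_l$ corrections to a bad register cell. Otherwise its initial balance comes from its children and has weight at most $|\mathcal I_{l-1}^+|+1$, where $|\mathcal I_0^+|=0$. A correction from a correctly read slot lowers $w(Q)$ by one. A correction from a misread slot raises it by at most one. So, if $\phi_l$ slots are misread, the round has at most
$$\min(2k_l,\ |\mathcal I_{l-1}^+|+1+2\phi_l)$$
corrections.

By (G4), $\sum_l\phi_l\le\varepsilon K$. The intervals $[K_{l-1},K_{l-1}+\min(k_l,|\mathcal I_{l-1}^+|)]$ have disjoint interiors. Each nondegenerate one lies in a component of $\Omega$ extended to the right by its own length. Their total length is thus at most $2|\Omega|$, and these rounds contain at most $C\varepsilon K$ corrections. This completes the proof of Lemma 5. ∎

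### 5.5. Proof of Theorem 3

Let $\bar r$ be a rate with $\bar r_1=1$, and put
$$N_i=\max\{n:\bar r_n\ge\delta_i\},\qquad e_i=N_i\delta_i^2 .$$
Call a choice of signals *admissible* if, for each nonzero signal of index $i$, both its depth and $b_i$ are at most $N_i/2$. The terms of (1) that depend on more than the last $n$ symbols then have $\delta_i\le\bar r_n$. Hence
$$\mathrm{var}_n\le C_*\bar r_n\qquad(n\ge1)\tag{10}$$
for an absolute constant $C_*$.

We may assume $r_1\le1$. Take $\bar r_n=1$ for $n\le n_0$ and $\bar r_n=r_n/C_*$ for $n>n_0$. Sorting the terms by size gives
$$S_{q^{2j}}(\bar r)\le q^2(e_1+\dots+e_j)+1 .$$
If $\kappa_0$ is large in terms of $\kappa$, the hypothesis of the theorem yields
$$e_1+\dots+e_j\ge\kappa j\tag{11}$$
for all $j$ beyond a bound independent of $n_0$. Since $e_1\ge n_0/q^2$, we can choose $n_0$ so that (11) holds for every $j$.

A *profile* is a sequence $f_1,\dots,f_I$, possibly empty, with $0\le f_i\le e_i$ and $f_1+\dots+f_j\ge\kappa j$ for $j\le I$. Its *mass* is $E=\sum f_i$. Suppose that $\kappa j\le E'\le f_1+\dots+f_j$. We can then *cut* the profile at $(j,E')$, by keeping the first $j$ partial sums and capping them at $E'$. The result is again a profile. Put $c_*=10^{-5}/\Gamma$.

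**Proposition 3.** *For every profile, there is a machine with admissible signals, size at least $c_*E$, height at most $I$ and span at most $\max(1,q^{2I}E^7)$. If $E\le M_0$, it is the base machine. Otherwise it is obtained by Proposition 1 or 2 from the machine of a profile of mass at most $E/2$.*

*Proof.* We use induction on $\lceil E\rceil$, and assume $E>M_0$. All sizes below are at least $c_*M_0$, and so they are large.

At index $i$ we use registers whose number of bits is the largest power of two not exceeding $f_i/(400\Gamma)$. Their length is at most $N_i/100$, so Propositions 1 and 2 produce admissible signals. The spans they produce are at most $q^{2I}E^7$. We need two preliminary observations.

*The small machine for $i$.* Cut the profile at $(\lfloor i/2\rfloor,\kappa\lfloor i/2\rfloor)$. The resulting mass is at most $E/2$. Its machine has height less than $i$, size at least $c_*\kappa i/3$ and span at most $q^{3i/2}$. Indeed, either it is the base machine, or $i\ge M_0/\kappa$ and then $q^i(\kappa i)^7\le q^{3i/2}$.

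*Thinning.* Consider a set of indices of mass at least $E/4$. First discard those with $f_i<400\Gamma q^2$. Since $I\le E/\kappa$, this removes mass at most $E/100$. Then, in increasing order, discard $i$ if $f_i<q^{i'-i}f_{i'}$ for some retained $i'<i$. This removes at most $1/(q-1)$ times the retained mass. The retained indices $i_1<\dots<i_L$ satisfy
$$k_l\ge q^2,\qquad n_{l+1}\ge8n_l,\qquad\frac E{4000\Gamma}\le K\le\frac E{400\Gamma},\qquad\log T'\le C(i_L+\log E).$$
In particular $\lfloor K/4\rfloor\ge c_*E$ and $\log T'\le\varepsilon^2c_*E/4\le\varepsilon^2K$.

*Case 1: some $f_i\ge E/100$.* The registers of index $i$ have $k\ge c_*E\ge c_*\kappa i$ bits. Proposition 1 applies to the small machine for $i$.

In the other cases all $f_i<E/100$. Let $j$ be the first index with $f_1+\dots+f_j\ge E/4$. This sum is at most $0.26E$. Put $\Delta=\lceil\log E\rceil$.

*Case 2: the indices greater than $j+\Delta$ have mass at least $E/4$.* Thin them, and take the machine of the profile $f_1,\dots,f_j$. It has $M\ge c_*E/4\ge K/1000$ and $\Theta\le q^{2j}E^7\le b_{i_1}$. So Proposition 2(a) applies.

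*Case 3: the indices in $(j,j+\Delta]$ have mass at least $0.49E$.* Those among them with $f_i\ge E/(10\Delta)$ have mass at least $0.39E$. Let $i_0$ be the first of these, and thin the others. Then
$$k_l\ge\frac E{8000\Gamma\Delta},\qquad T'/n_l\le E^C\le2^{k_l},\qquad\log T'\le C(i_0+\log E).$$

If $i_0>E^{1/20}$, take the small machine for $i_0$. It satisfies $\log T'\le\varepsilon^2M$. Its span is at most $q^{3i_0/2}$, so both $q^2\Theta$ and $2KT$ are at most $n_1$.

If $i_0\le E^{1/20}$, cut the profile at $(i_0,\kappa E^{1/20})$. This is possible because $f_{i_0}\ge E/(10\Delta)$. The resulting machine has
$$M\ge c_*\kappa E^{1/20}\ge\varepsilon^{-2}\log T',\qquad\Theta\le q^{2i_0}E^{1/2}\le n_1/q^2 .$$
Moreover $\log n_l\le CE^{1/20}\le k_l$.

In both situations Proposition 2(b) applies. ∎

Now apply Proposition 3 to the profile $e_1,\dots,e_I$, with $I$ large. The masses at least double along the resulting sequence of extensions. By (5), in any compatible stationary chain, the states of the last machine and of the base machine have different parities with probability at most
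$$C\sum_{j\ge0}(2^jc_*M_0)^{-1/2}\le1/4 .$$

For $\sigma\in\{0,1\}$, give the last machine the constant program $F\equiv\sigma$, and set all remaining signals to zero. Let $P_{I,\sigma}$ be the resulting kernel, and let $\mu_{I,\sigma}$ be a compatible stationary law. The state of the last machine is $\sigma$ unless that machine failed during the preceding period. Hence, under $\mu_{I,\sigma}$, the third component of $\beta_0$ has parity $\sigma$ with probability at least $2/3$.

The kernels $P_{I,0}$ and $P_{I,1}$ differ only in signals of index at least the height $H_I$ of the last machine. The size of that machine lies between $c_*\kappa I$ and $e_1+\dots+e_{H_I}$. So $H_I\to\infty$, and $\|P_{I,0}-P_{I,1}\|_\infty\to0$.

By (10) and the Arzelà–Ascoli theorem, along a subsequence both kernels converge uniformly to one kernel $P$, and $\mu_{I,\sigma}$ converges weakly to some $\mu_\sigma$. The kernel $P$ is regular and has $\mathrm{var}_n\le r_n$ for $n>n_0$. Uniform convergence implies that $\mu_0$ and $\mu_1$ are compatible with $P$. They give different laws to $\beta_0$, so $P$ has a phase transition. ∎

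### 5.6. Proof of Corollary 2

Let $\psi_j=\inf_{2^{-j}\le u\le1}\varphi(u)/u^2$ for $j\ge0$. This sequence is positive and non-increasing.

Suppose that a regular kernel has a phase transition. Let $H_j$ be the sum of $\mathrm{var}_n^2$ over those $n$ with $\mathrm{var}_n\ge2^{-j}$, and let $H_{-1}=0$. By Theorem 2, there are $\theta,\theta'>0$ such that
$$H_j\ge S_{4^j}(\mathrm{var})-1\ge\theta j-\theta'\qquad\text{for all }j\ge0 .$$
Summation by parts gives
$$\sum_n\varphi(\mathrm{var}_n)\ge\sum_{j\ge0}\psi_j(H_j-H_{j-1})\ge\theta\sum_{j\ge1}\psi_j-\theta'\psi_0 .$$
So if $\sum\psi_j=\infty$, summability of $\varphi(\mathrm{var}_n)$ implies uniqueness.

Conversely, suppose that $\sum\psi_j<\infty$. For $j\ge1$ choose $u_j\in[2^{-j},1]$ with $\varphi(u_j)\le2\psi_ju_j^2$. Then $u_j\to0$. Fix an integer $\lambda>2\kappa_0$, take $\lambda\lceil u_j^{-2}\rceil$ copies of each $u_j$, and arrange them in non-increasing order. This gives a rate $r$ with
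$$\sum_n\varphi(r_n)\le4\lambda\sum_j\psi_j<\infty .$$
There are at most $2\lambda4^j$ copies of $u_1,\dots,u_j$, and their squares add up to at least $\lambda j$. Hence $\liminf S_n(r)/\log n\ge\lambda/2>\kappa_0$. Theorem 3 now provides a regular kernel with a phase transition and $\sum\varphi(\mathrm{var}_n)<\infty$. ∎
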